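\documentclass[12pt]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\alb}{\operatorname{alb}}
\newcommand{\im}{\operatorname{im}}
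\newcommand{\rk}{\operatorname{rank}}
\newcommand{\nr}{{\operatorname{nr}}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathcal G}}

\title[The global Brauer-Manin pairing]
{The global Brauer-Manin pairing for abelian varieties and their quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14C25; Secondary: 14F22, 14G12, 11G10}
\keywords{Zero-cycles; Brauer-Manin pairing; abelian varieties;
Kummer varieties; Selmer groups}

\begin{document}

\begin{abstract}
Colliot-Th\'el\`ene, Sansuc, Kato and Saito conjectured that, on a smooth
projective variety over a number field, the adelic zero-cycles orthogonal
to the Brauer group are the limits of global zero-cycles. Assuming
finiteness of Tate-Shafarevich groups, we prove this for abelian varieties
of arbitrary dimension satisfying an explicit genericity condition, for
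their Kummer varieties, and for almost all varieties
$z^2=f_1(x_1)\cdots f_r(x_r)$ with $f_i$ of odd degree. The cycles are
built from points of quadratic and dihedral twists with prescribed
Kummer class.
\end{abstract}

\maketitle

\section{Introduction}
The Brauer-Manin pairing compares the Brauer group of a variety with its
Chow group of zero-cycles. Over a $p$-adic field, its left kernel was
studied by Geisser and Morin \cite{GM}. The main reason to consider the
local pairings is that their sum should tell which families of local
cycles are global. Let $X$ be a smooth, projective, geometrically
connected variety over a number field $k$. Put
$\overline{\CH}_0(X_v)=\CH_0(X_{k_v})$ for a finite place $v$, and divide
this group by the norms from $\bar k_v$ for an infinite place.
Colliot-Th\'el\`ene and Sansuc \cite{CTS}, Kato and Saito \cite{KS2}, and
Colliot-Th\'el\`ene \cite{CT} conjectured that the complex
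\begin{equation}\tag{E}\label{E}
\CH_0(X)^\wedge\to \prod_v\overline{\CH}_0(X_v)^\wedge\to
\Hom(\Br(X),\Q/\Z)
\end{equation}
is exact, where $M^\wedge=\lim_n M/n$; see \cite[\S1]{HW1}.

Saito \cite{Sa} proved this for curves whose Jacobian has finite
Tate-Shafarevich group. Harpaz and Wittenberg proved it for homogeneous
spaces of linear groups \cite{HW2}, and showed that it is compatible with
rationally connected fibrations over curves \cite{HW1}. In all these cases
$H^2(X,\mathcal O_X)=0$. For K3 surfaces and Kummer varieties, forms of the
conjecture have been deduced from the corresponding conjecture on rational
points \cite{Ie}, \cite{BN}. There are results at particular primes for
certain products of elliptic curves and Kummer surfaces \cite{GK},
\cite{GL}, \cite{Wi}, and conditional results on the existence of points or
of zero-cycles of degree one \cite{SSD}, \cite{HS}, \cite{CSS}. For an
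abelian variety, the Cassels-Tate sequence accounts for the sum of a
zero-cycle, but says nothing about the Albanese kernel.

Let $A_1,\ldots,A_r$ be principally polarized abelian varieties over $k$, of
dimensions $g_i\geq 1$. A place of odd residue characteristic is
\emph{nodal for $A_i$} if the special fiber of the N\'eron model of $A_i$ is
connected and semi-abelian of toric rank one, and the $A_j$ with $j\ne i$
have good reduction. We call the family \emph{general} if for every $i$:

\smallskip
(G1) $A_i$ has three nodal places of different residue characteristics.

(G2) The Galois group acts on $A_i[2]$ through the full symmetric group
$S_{2g_i+1}$, and $A_i[2]$ is the sum zero part of the permutation module.

(G3) For every odd prime $p$, the Galois image on $A_i[p]$ contains
$\Sp(A_i[p])$.
\smallskip

These conditions hold for the Jacobians of almost all tuples of
hyperelliptic curves of odd degree over $\Q$, see Example \ref{exhyp}.

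For each $i$, let $Y_i$ be either $A_i$ with base point $o_i=0$, or a curve
with Jacobian $A_i$ and a rational point $o_i$. Let
$\Gamma\subseteq\{\pm1\}^r$ be a subgroup. If $Y_i$ is a curve and the $i$th
projection of $\Gamma$ is non-trivial, we require $Y_i$ to have a
hyperelliptic involution fixing $o_i$. Then $\Gamma$ acts on $Y=\prod Y_i$.

\begin{theorem}\label{main}
Assume that $A_1,\ldots,A_r$ is general, and that the Tate-Shafarevich
groups of the $A_i$ over finite extensions of $k$ are finite. Then
\eqref{E} is exact for every smooth projective model $X$ of $Y/\Gamma$.
\end{theorem}

\begin{corollary}\label{cor}
Under the same hypotheses, \eqref{E} is exact for

1) the abelian variety $A=\prod A_i$;

2) the Kummer variety of $A$;

3) smooth projective models of $z^2=f_1(x_1)\cdots f_r(x_r)$, if $A_i$ is the
Jacobian of $y^2=f_i(x)$ with $f_i$ of odd degree.
\end{corollary}

For $r\geq2$, the varieties in 3) have Kodaira dimension zero if the $f_i$
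are cubic, and are of general type if all degrees are at least $5$.
The essential part of Theorem \ref{main} concerns the Albanese kernel
$T(X)\subseteq\CH_0(X)$.

\begin{theorem}\label{approx}
Let $X$ be as in Theorem \ref{main}, $S$ a finite set of places, $n\geq1$,
and $t_v\in T(X_v)$ for $v\in S$. Then there is a $t\in T(X)$ with
$t-t_v\in n\CH_0(X_v)$ for all $v\in S$.
\end{theorem}

Nothing is assumed about the reduction at the places dividing $n$, and we do
not need finiteness of $\CH_0(X_v)/n$. On the other hand, the results are
conditional. Some hypothesis on Tate-Shafarevich groups is necessary: for an
elliptic curve, exactness of \eqref{E} is equivalent to the vanishing of the
divisible part of $\Sh$ \cite[\S1]{HW1}. The genericity is a limitation of
the method, which does not cover complex multiplication or isogenous
factors.

To construct cycles we choose a cyclic twist of $A$ whose Selmer group is
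generated, on each factor, by a class given in advance. Finiteness of $\Sh$
then forces this class to come from a point. The use of parity to produce
points is due to Swinnerton-Dyer, see \cite{SSD}. For quadratic twists we
follow Mazur and Rubin \cite{MR2} and Harpaz and Skorobogatov \cite{HS}; at
odd primes we use the dihedral parity theorem of \cite{MR1}. A point of a
twist has trace zero, so that its orbit gives an element of the Albanese
kernel. We calculate the local leading terms of such elements in the
filtration by Pontryagin powers, which goes back to Bloch \cite{Bl} and was
studied over arbitrary fields by Gazaki \cite{Ga}, and conclude by successive
approximation. On an abelian variety there is a second kind of generator,
the difference between the norm of a cycle and the cycle of a norm. It is
treated with twists which are not locally trivial.

\subsection*{Notation:}
We write $G_F$ for the absolute Galois group of a field $F$, and
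$X_v=X_{k_v}$. We decompose $A=A^+\times A^-$ and $Y=Y^+\times Y^-$, where the
sign $+$ collects the factors on which $\Gamma$ acts trivially. Since $\CH_0$
and $\Br$ are birational invariants, we take $X=Y^+\times X^-$ for a projective
resolution $X^-$ of $Y^-/\Gamma$. The Albanese variety of $X$ is $A^+$ (Lemma
\ref{good}), and $T(X_F)$ is the kernel of
$$(\deg,\alb):\CH_0(X_F)\to\Z\oplus A^+(F).$$
Products of zero-cycles on an abelian variety are Pontryagin products, with
unit $1=[0]$, and $u_a=[a]-[0]$. The letter $\delta$ denotes the Kummer map for
multiplication by a prime $p$, and $M^{\wedge p}$ is the $p$-adic completion.
All Tate-Shafarevich groups that occur are finite by the hypothesis of
Theorem \ref{main}, because finiteness descends from a finite extension.

\section{Zero-cycles over local fields}
For a field $F\supseteq k$ and $\tau\in\Hom(G_F,\Gamma)$, let $Y^\tau$ and
$A^\tau$ be the twists of $Y_F$ and $A_F$. If $Y_i$ is a curve, the Poincar\'e
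bundle gives a correspondence from $A_i^\tau$ to $Y_i^\tau$ which sends $[a]$
to the divisor class $[o_i]+a$. If $Y_i=A_i$ we take the identity. Composing
the product of these correspondences with the rational map
$Y^\tau\dashrightarrow X_F$, we get
$$\rho^\tau:\CH_0(A^\tau)\to\CH_0(X_F).$$
These maps commute with extension of scalars and with norms. We have
$\rho^\tau[\gamma a]=\rho^\tau[a]$ for $\gamma\in\Gamma$. The degree of
$\rho^\tau(z)$ is that of $z$, and $\alb\rho^\tau(z)$ is the $A^+$-component of
the sum of $z$. In particular $(\deg,\alb)$ is surjective. We write $\rho$ if
$\tau$ is trivial.

\begin{lemma}\label{points}
1) For $a\in A^+(F)$ we have $\rho^\tau[a]=\rho[a]$.

2) The group $\CH_0(X_F)$ is generated by the norms of the classes
$\rho^\tau[a]$, for $F'/F$ finite, $\tau\in\Hom(G_{F'},\Gamma)$ and
$a\in A^\tau(F')$.
\end{lemma}

\begin{proof}
1) We have to show that the image in $\CH_0(X_F^-)$ of the base point of
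$(Y^-)^\tau$ is independent of $\tau$. Let $D$ be the exceptional divisor of
the blow-up $Y'$ of $Y^-$ in the base point. It is a projective space on which
$\Gamma$ acts diagonally, so $D^\tau$ is a projective space and $D/\Gamma$ is
rational. As $Y'/\Gamma$ is normal, its rational map to $X^-$ is defined at the
generic point of $D/\Gamma$. The class in question is the image of a general
$F$-point of $D^\tau$, hence of a general $F$-point of $D/\Gamma$. Any two such
points have the same class because $D/\Gamma$ is rational.

2) By the moving lemma it suffices to consider closed points $x$ of a dense
open subset over which $Y$ is a $\Gamma$-torsor. If $\tau$ is the class of the
fiber, then $x$ lifts to a point $y\in Y^\tau(F(x))$, and $[x]$ is the norm of
$\rho^\tau[y-o]$.
\end{proof}

Fix a place $v$, and write $N_F$ for the norm from a finite extension $F$ down
to $k_v$. Let $\mathcal P_v\subseteq T(X_v)$ be the group generated by all
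classes $N_F\rho^\tau(u_au_b)$, and let $\equiv$ denote congruence modulo
$\mathcal P_v$. Since $u_{a+b}=u_a+u_b+u_au_b$, the class $N_F\rho^\tau(u_a)$ is
additive in $a$ modulo $\mathcal P_v$. If $A_i$ is a factor of $A^-$ and
$a\in A_i^\tau(F)$, then $\rho^\tau(u_a)=\rho^\tau(u_{-a})$, so that
\begin{equation}\label{two}
N_F\rho^\tau(u_{2a})\equiv 2N_F\rho^\tau(u_a)\equiv0.
\end{equation}
For finite extensions $F'/F/k_v$ and $a\in A^+(F')$, put
$$c_{F'/F}(a)=N_{F'}\rho(u_a)-N_F\rho(u_{N_{F'/F}a})\in T(X_v).$$
This is again additive in $a$ modulo $\mathcal P_v$, and
\begin{equation}\label{crel}
c_{F'/F}(\gamma a-a)\equiv0,\qquad c_{F'/F}(b)\equiv0
\end{equation}
for every automorphism $\gamma$ of $F'/F$ and every $b\in A^+(F)$.

\begin{proposition}\label{gens}
For any prime $p$, the $\Z_{(p)}$-module $T(X_v)\otimes\Z_{(p)}$ is generated by

(I) the group $\mathcal P_v$;

(II) the classes $N_F\rho^\tau(u_a)$ with $a\in A_i^\tau(F)$, for $A_i$ a factor
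of $A^-$;

(III) the classes $c_{F'/F}(a)$ with $F'/F$ cyclic of degree $p$.
\end{proposition}

\begin{proof}
Write $t\in T(X_v)$ as $\sum n_jN_{F_j}\rho^{\tau_j}[a_j]$. Since $\deg t=0$,
Lemma \ref{points}(1) gives $t=\sum n_jN_{F_j}\rho^{\tau_j}(u_{a_j})$. Modulo
(I) and (II) we can assume $a_j\in A^+(F_j)$, and then that $\tau_j$ is
trivial. From $\alb t=0$ we get $t\equiv\sum n_jc_{F_j/k_v}(a_j)$.

Given $F/k_v$, let $E$ be the fixed field of a $p$-Sylow subgroup of the Galois
group of its normal closure, and write $F\otimes_{k_v}E=\prod E_j$. Extending
scalars to $E$ and taking the norm, we find
$$[E:k_v]\,c_{F/k_v}(a)\equiv\sum_jc_{E_j/E}(a).$$
Here $[E:k_v]$ is prime to $p$, and each $E_j/E$ is a tower of cyclic extensions
of degree $p$. We conclude with the formula
$c_{F''/F}(a)=c_{F''/F'}(a)+c_{F'/F}(N_{F''/F'}a)$.
\end{proof}

The next lemma replaces the finiteness of $\CH_0(X_v)/n$.

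\begin{lemma}\label{nilp}
Let $B$ be an abelian variety over a finite extension $F$ of $k_v$, let
$I\subseteq\Z[B(F)]$ be the augmentation ideal, and let $n$ be a power of $p$.
Then $I^m$ maps to zero in $\CH_0(B)/n$ for large $m$.
\end{lemma}

\begin{proof}
By Bertini's theorem, every $a\in B(F)$ lies together with $0$ on a smooth
geometrically connected curve $C\subseteq B$ whose genus $h$ is bounded
independently of $a$. We claim that $u_a^{h+1}=0$ in $\CH_0(B)$.

On the symmetric power $C^{(h+1)}$, let $D_x$ be the divisor $x+C^{(h)}$. The
line bundle $\mathcal O(D_x)$ is the norm of $\mathcal O_C(x)$ along the
universal divisor, so it restricts on $D_y\cong C^{(h)}$ to the analogous line
bundle. By induction, the intersection product $D_a^j\cdot D_0^{h+1-j}$ is the
class of the point $j[a]+(h+1-j)[0]$. Hence the sum map $C^{(h+1)}\to B$ sends
$(D_a-D_0)^{h+1}$ to $u_a^{h+1}$. But $D_a-D_0$ is algebraically trivial, so it
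is pulled back from the Jacobian of $C$, which has dimension $h$. This proves
the claim.

By the binomial formula there is an $s$ with $[p^sa]=(1+u_a)^{p^s}=1$ in
$\CH_0(B)/n$ for all $a$. Thus the map factors through the group ring over
$\Z/n$ of the finite $p$-group $B(F)/p^s$, whose augmentation ideal is
nilpotent.
\end{proof}

\begin{lemma}\label{good}
The map $X\to A^+$ induces an isomorphism on the geometric abelian fundamental
groups. If $v\nmid p$ is a finite place of good reduction for $X$ and $A$, then
$\CH_0(X_v)/p^e\cong\Z/p^e\oplus A^+(k_v)/p^e$ for all $e$.
\end{lemma}

\begin{proof}
For the first statement we show that $H_1(X^-(\mathbb C),\Z)=0$. Resolving
quotient singularities does not change the fundamental group
\cite[Thm.\ 7.8]{Ko}. As $\Gamma$ has a fixed point,
$\pi_1(Y^-)\to\pi_1(Y^-/\Gamma)$ is surjective \cite{Ar}. Each axis
$Y_i\to Y^-/\Gamma$ through the base point factors through $Y_i/\pm1$. This is
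$\mathbb P^1$ or a singular Kummer variety, hence simply connected, again by
\cite{Ar}.

By Saito and Sato \cite{SS}, specialization identifies $\CH_0(X_v)/p^e$ with
$\CH_0(X_s)/p^e$ for the special fiber $X_s$, and by Kato and Saito \cite{KS1}
this is $\pi_1^{\rm ab}(X_s)/p^e$. The first statement shows that it is an
extension of $\Z/p^e$ by the Frobenius coinvariants of $A^+[p^e]$. Therefore the
surjection $(\deg,\alb)$ modulo $p^e$ is a map between groups of the same
order.
\end{proof}

\section{Selmer groups}\label{selmer}
In this section and the next we fix a prime $p$, and $k$ is any number field.
We call $A_1,\ldots,A_r$ \emph{$p$-general} if (G2) holds, (G3) holds for the
prime $p$ in case $p$ is odd, and for each $i$ we are given a nodal place
$v_i\nmid p$ for $A_i$.

Let $N_i\subseteq G_k$ be the closed normal subgroup generated by inertia at
$v_i$. It acts trivially on $\mu_p$ and on $A_j[p]$ for $j\neq i$. By
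Grothendieck's description of the monodromy pairing, inertia at $v_i$ acts on
$A_i[p]$ through the group generated by a non-trivial transvection. So $N_i$
acts on $A_i[p]$ through $G_i=\Sp(A_i[p])$ if $p$ is odd, and through
$G_i=S_{2g_i+1}$ if $p=2$. It follows that a family stays $p$-general after
quadratic twists and finite extensions which are unramified above all the
$v_i$.

The $G_i$-module $A_i[p]$ is simple with $\End_{G_i}(A_i[p])=\F_p$, we have
$H^1(G_i,A_i[p])=0$, and $G_i$ contains elements with fixed space of dimension
$0$ and of dimension $1$. For odd $p$ this is clear, using $-1\in G_i$. For
$p=2$ it is \cite[Lemma 2.1]{HS}.

\subsection*{Cyclic twists}
Let $L/F$ be a cyclic extension of degree $p$ with generator $\gamma$; we allow
the split algebra $L=F^p$. Put $\pi=\gamma-1$ and $N=\sum_j\gamma^j$, and let
$B=\prod B_i$ be the kernel of $N$ on the Weil restriction of $A$ from $L$ to
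$F$. Then $\pi$ is an isogeny of $B$ with kernel $A[p]$, and we have a Kummer
map
$$\delta_L:B(F)/\pi\hookrightarrow H^1(F,A[p]),\qquad
B(F)=\{P\in A(L)\mid NP=0\}.$$
Replacing $\gamma$ by $\gamma^{-1}$ changes the sign of $\delta_L$. For $p=2$,
$B$ is the quadratic twist and $\delta_L$ is its usual Kummer map.

\begin{lemma}\label{kummer}
For $x\in A(L)$ we have $\delta_L(\pi x)=-\delta(Nx)$. Conversely, if
$P\in B(F)$ and $a\in A(F)$ satisfy $\delta_L(P)=\delta(a)$, then $P=\pi x$ for
some $x\in A(L)$ with $Nx=-a$.
\end{lemma}

\begin{proof}
If $py=Nx$ with $y\in A(\bar F)$, then $x-y\in B(\bar F)$ and
$\pi(x-y)=\pi x$. For the converse, choose $R\in B(\bar F)$ and $y\in A(\bar F)$
with $\pi R=P$ and $py=a$ which define the same cocycle, and put $x=R-y$.
\end{proof}

In particular $\im\delta_L=\im\delta$ if $L$ is split. We use the following
known results.

\begin{proposition}\label{known}
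1) There are quadratic forms $q_v$ on $H^1(k_v,A_i[p])$, with the local Tate
pairing as associated bilinear form, whose sum vanishes on global classes. For
every cyclic or split $L/k_v$ of degree $p$, the group $\im\delta_L$ is its own
orthogonal complement, and $q_v$ vanishes on it.

2) We have $\rk A_i(k)\equiv\dim\Sel_p(A_i/k)\pmod2$.

3) Let $p$ be odd, let $L/k$ be dihedral of degree $2p$ with quadratic subfield
$K$, and assume $A_i(K)[p]=0$. Then the twist $B_i$ attached to $L/K$ satisfies
$\dim B_i(K)/\pi\equiv\dim\Sel_\pi(B_i/K)\pmod2$.
\end{proposition}

For odd $p$, take $q_v(x)=\frac12\langle x,x\rangle_v$; then 1) is
\cite[Prop.\ 4.4]{MR1}. For $p=2$ it is \cite[\S4]{PR}, applied to the theta
group of the pull-back of the Poincar\'e bundle along the diagonal. This line
bundle is totally symmetric, so $-1$ acts trivially on its theta group
\cite[\S2]{Mu}, and $q_v$ is the same for all quadratic twists; see also
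\cite[\S5]{Mo}. Statement 2) holds because $\Sh$ is finite and the Cassels-Tate
pairing is alternating on its $p$-part. For $p=2$ the latter follows from
$H^1(G_i,A_i[2])=0$ by \cite{PS} and \cite[\S5]{HS}. Statement 3) is
\cite[\S6 and App.\ A]{MR1} together with finiteness of $\Sh$. As explained in
the introduction of \cite{MR1}, the results of that paper hold for principally
polarized abelian varieties.

\begin{lemma}\label{local}
Let $v\nmid p$ be a finite place and $L/k_v$ cyclic of degree $p$.

1) If $L/k_v$ is unramified and the N\'eron model of $A$ has connected special
fiber, then $\im\delta_L=\im\delta=H^1_\nr(k_v,A[p])$, and $B(k_v)=\pi A(L)$.

2) If $L/k_v$ is ramified and $A$ has good reduction, then
$\im\delta_L\cap\im\delta=0$.
\end{lemma}

\begin{proof}
1) Over $k_v^\nr$ we have $B\cong A^{p-1}$, and $A(k_v^\nr)$ is $p$-divisible.
Hence both images are unramified, and they have the same order as $H^1_\nr$,
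namely $|A(k_v)[p]|$. The last statement now follows from Lemma \ref{kummer}.

2) By Lemma \ref{kummer} the intersection is $\delta(NA(L))$. Reduction
identifies $A(L)/p$ with $A(k_v)/p$, and $N$ acts on this group as
multiplication by $p$.
\end{proof}

\subsection*{Changing the local conditions}
For $p=2$ let $K=k$, and let $\eta$ be the trivial character. For odd $p$ let
$K/k$ be a quadratic extension, unramified at the $v_i$, with character $\eta$.
Put $M_i^+=A_i[p]$, and for odd $p$ also $M_i^-=A_i^\eta[p]$. For $p=2$, all
terms with the sign $-$ are to be omitted.

Let $S$ be a finite set of places containing the infinite places, the places
above $p$, the places of bad reduction, and those which ramify in $K$. We fix a
place $w\in S$, different from the $v_i$ and split in $K$, and a character
$\chi_w:G_{k_w}\to\Z/p$, possibly trivial. It defines a cyclic or split algebra
$F'/k_w$.

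Consider primes $\ell\notin S$ which split completely in $K(\mu_p)$. We call
$\ell$ \emph{silent} if $A(k_\ell)[p]=0$. We call it an \emph{$i$-prime} if
$A_i(k_\ell)[p]$ has order $p$ and $A_j(k_\ell)[p]=0$ for $j\ne i$. The group
$H^1(k_\ell,M_i^\pm)$ vanishes for silent primes, and for $j$-primes with
$j\ne i$. For an $i$-prime it is a plane with exactly two lines on which
$q_\ell$ vanishes. One is $H^1_\nr$, and we call the other one
\emph{transverse}. By Lemma \ref{local}(2), the transverse line is
$\im\delta_L$ for every ramified $L/k_\ell$.

For a finite set $T$ of $i$-primes, define
$\Sel_i^\pm(T)\subseteq H^1(k,M_i^\pm)$ by the following local conditions: the
transverse line at the primes of $T$, the group $\im\delta_{F'}$ at $w$, and
$\im\delta$ at all other places. The first part of the next lemma is standard,
compare \cite{Ho}, \cite{MR2}.

\begin{lemma}\label{switch}
1) Let $\ell\notin T$ be an $i$-prime. If $\loc_\ell$ is non-zero on
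$\Se_{}\Sel_i^\pm(T)$, then its kernel is $\Sel_i^\pm(T\cup\{\ell\})$. Otherwise
$\Sel_i^\pm(T\cup\{\ell\})$ contains $\Sel_i^\pm(T)$ with codimension one.

2) Let $\varphi^\pm$ be linear forms on finite subspaces
$V^\pm\subseteq H^1(k,M_i^\pm)$. Then there are infinitely many $i$-primes
$\ell$ such that $\loc_\ell$ and $\varphi^\pm$ have the same kernel on $V^\pm$,
for both signs.
\end{lemma}

\begin{proof}
1) Remove the condition at $\ell$. By Poitou-Tate duality the image of the
resulting Selmer group in $H^1(k_\ell,M_i^\pm)$ is a line, and $q_\ell$ vanishes
on it by Proposition \ref{known}(1). It is the unramified line in the first
case and the transverse line in the second.

2) Let $k_0=K(\mu_p,A[p])$ and $H=\Gal(k_0/k)$. The image of $N_i$ is a normal
subgroup $G_i\subseteq H$. Hence $H^1(H,M_i^\pm)=0$, and $V^\pm$ injects into
$\Hom(G_{k_0},M_i^\pm)$. The $H$-modules $M_i^\pm$ are absolutely simple. They
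are not isomorphic, since a $G_i$-linear map between them is a scalar and
$\eta\neq1$. So the evaluation map
$$G_{k_0}\to\Hom(V^+,M_i^+)\oplus\Hom(V^-,M_i^-)$$
is surjective. Choose $g\in N_1\cdots N_r$ with fixed space of dimension one on
$A_i[p]$ and zero on the other $A_j[p]$; it acts trivially on $K(\mu_p)$. For a
cocycle $x$ and $h\in G_{k_0}$ we have $x(hg)=x(h)+x(g)$. We can therefore choose
$h$ such that $x\mapsto x(hg)\in M_i^\pm/(g-1)\cong\F_p$ is $\varphi^\pm$. Now
apply Chebotarev's theorem to $hg$.
\end{proof}

We call $\sigma=(\sigma_i)\in H^1(k,A[p])$ \emph{admissible} if each $\sigma_i$
satisfies the local conditions of $\Sel_i^+(\emptyset)$, except possibly at one
$i$-prime $\ell$. In that case $q_\ell(\sigma_i)=0$ by reciprocity, so that
$\sigma_i$ lies in $\Sel_i^+(\emptyset)$ or in $\Sel_i^+(\{\ell\})$.

\begin{lemma}\label{lift}
Let $\alpha_v\in H^1(k_v,A[p])$, for $v\in S$, satisfy the local conditions
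above. Then there is an admissible class with these localizations.
\end{lemma}

\begin{proof}
We treat each factor separately. Let $V^+\subseteq H^1(k,M_i^+)$ be the finite
group of classes unramified outside $S$, and put
$\varphi^+(y)=\sum_{v\in S}\langle\alpha_{v,i},y\rangle_v$. Choose $\ell$ as in
Lemma \ref{switch}(2). Then $(\alpha_{v,i})$ is orthogonal to all classes which
are unramified outside $S\cup\{\ell\}$ and trivial at $\ell$. By Poitou-Tate
duality it comes from a class unramified outside $S\cup\{\ell\}$.
\end{proof}

\begin{lemma}\label{reduce}
Let $\sigma$ be admissible with $\sigma_i\neq0$. If $p$ is odd, assume that
$\rk A_i(K)$ is odd. Then there is a set $T$ with $\Sel_i^+(T)=\F_p\sigma_i$ and
$\Sel_i^-(T)=0$.
\end{lemma}

\begin{proof}
Start with any $T$ for which $\sigma_i\in\Sel_i^+(T)$, and put
$d^+=\dim\Sel_i^+(T)-1$ and $d^-=\dim\Sel_i^-(T)$. By Lemma \ref{switch} we can
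add a prime at which $\sigma_i$ is trivial, in such a way that each of $d^\pm$
goes up by one or, if it is positive, goes down by one, as we wish. The class
$\sigma_i$ stays in the Selmer group. This proves the lemma for $p=2$.

For odd $p$ it suffices to show that $d^++d^-$ is even. Each prime of $T$
changes both dimensions by one. Replacing $\im\delta$ by $\im\delta_{F'}$ at $w$
changes both by the same amount modulo $2$, by \cite[Thm.\ 1.4]{MR1}. So
Proposition \ref{known}(2) gives
$d^++d^-+1\equiv\rk A_i(k)+\rk A_i^\eta(k)=\rk A_i(K)$.
\end{proof}

\section{Points with given Kummer class}
We keep the notation of the previous section, and first realize the groups
$\Sel_i^\pm(T)$ by a twist.

\begin{lemma}\label{char}
Let $T_i$ be finite sets of $i$-primes, and let $\ell_0$ be a silent prime.
There is a cyclic extension $L/K$ of degree $p$, dihedral over $k$ if $p$ is
odd, with the following properties.

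1) Outside $S$, it is ramified above $\ell_0$ and above the $T_i$, and otherwise
only above silent primes.

2) Its completion is $F'$ at each place above $w$. It is split above the other
places of $S$, except that for $p=2$ it is only unramified at the $v_i$.

3) If $p=2$, $\chi_w=0$, and all $|T_i|$ are even, then it is split at the $v_i$
as well.

The corresponding twist satisfies
$\Sel_\pi(B_i/K)=\Sel_i^+(T_i)\oplus\Sel_i^-(T_i)$.
\end{lemma}

\begin{proof}
We look for a class in $H^1(k,\Z/p\otimes\eta)$. Let $T$ be the union of
$\{\ell_0\}$ and the $T_i$. Choose ramified characters $\chi_\ell$ for
$\ell\in T$, and put $\chi_v=0$ for $v\in S$, $v\ne w$. Let
$U\subseteq H^1(k,\mu_p\otimes\eta)$ consist of the classes which are unramified
outside $S\cup T$ and trivial at all silent primes outside $T$. It is cut out of
a finite group by finitely many silent primes. By Poitou-Tate duality, the
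$\chi_v$ come from a global class which, outside $S\cup T$, ramifies only at
silent primes, provided that
\begin{equation}\label{obst}
\sum_{v\in S\cup T}\langle\chi_v,u\rangle_v=0\quad\text{for all }u\in U.
\end{equation}
Since $[K(\mu_p):k]$ is prime to $p$, we can view $u\in U$ as a homomorphism on
$G_{K(\mu_p)}$. By Chebotarev's theorem it vanishes on all elements without
non-zero fixed vector in $A[p]$.

For odd $p$, the group $G_{K(\mu_p)}$ acts through $\prod\Sp(A_i[p])$. This
product is generated by elements without fixed vectors, as one sees from $-1$
and the negatives of transvections. Hence $U=0$.

For $p=2$, the tuples of $(2g_i+1)$-cycles generate the product of the
alternating groups. So $U$ is spanned by the sign characters $\Delta_i$. The
character $\Delta_i$ is ramified at $v_i$ and unramified at $v_j$ for $j\ne i$.
We can thus achieve \eqref{obst} by replacing some of the $\chi_{v_i}$ by the
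unramified quadratic character. A permutation is odd exactly if its fixed space
in $A_i[2]$ has odd dimension. So if $\chi_w=0$, the sum \eqref{obst} for
$u=\Delta_i$ is $|T_i|$ modulo $2$, which gives 3).

Finally, the local conditions of $\Sel_\pi(B_i/K)$ agree with those of
$\Sel_i^\pm(T_i)$ by Lemmas \ref{kummer} and \ref{local}.
\end{proof}

\begin{corollary}\label{odd}
Given a $p$-general family and a finite set $S$ of places, there is a quadratic
extension of $k$, unramified at the $v_i$ and split at the other places of $S$,
over which all $A_i$ have odd rank.
\end{corollary}

\begin{proof}
The family is also $2$-general. Enlarge $S$ and apply Lemma \ref{char} for the
prime $2$, with $\chi_w=0$ and each $T_i$ consisting of one prime. By Lemma
\ref{switch}(1) and Proposition \ref{known}(2), the ranks of $A_i$ and of its
twist have different parity.
\end{proof}

\begin{theorem}\label{twist}
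Let $\sigma\in H^1(k,A[p])$ be admissible. If $p$ is odd, assume that all
$A_i(K)$ have odd rank. Then there are an extension $L/K$ satisfying Lemma
\ref{char}(2) and a point $P\in A(L)$ such that
$$NP=0\qquad\text{and}\qquad\delta_L(P)=\sigma|_K.$$
We can choose $L$ to ramify above any given silent prime. If $p=2$, $\chi_w=0$,
and all $A_i(k)$ have odd rank, we can choose $L$ to be split at all places of
$S$.
\end{theorem}

\begin{proof}
If $\sigma_i=0$, put $T_i=\emptyset$ and $P_i=0$. Otherwise choose $T_i$ by
Lemma \ref{reduce}. Lemma \ref{char} gives an extension $L$ such that
$\Sel_\pi(B_i/K)=\F_p\sigma_i$ whenever $\sigma_i\ne0$. By Proposition
\ref{known}(3), or by Proposition \ref{known}(2) for $B_i$ if $p=2$, the
subgroup $B_i(K)/\pi$ has odd dimension. Hence it contains $\sigma_i$.

In the situation of the last statement, $\Sel_i^+(\emptyset)$ and
$\Sel_i^+(T_i)$ both have odd dimension. So $|T_i|$ is even, and Lemma
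\ref{char}(3) applies.
\end{proof}

\section{Approximation in the Albanese kernel}
We return to the situation of the introduction and prove Theorem \ref{approx}.
We can assume that $n$ is a power of a prime $p$, and that $S$ contains the
infinite places, the places above $p$, and the places of bad reduction of $A$.
Let $\G$ be the image of
$$T(X)\to\bigoplus_{v\in S}\CH_0(X_v)/n.$$
We identify a class in $\CH_0(X_v)$ with the family which is zero at the other
places. We have to show that $\G$ contains the three kinds of generators of
Proposition \ref{gens}.

\begin{lemma}\label{glob}
Let $v\in S$, let $F/k_v$ be finite, $\tau\in\Hom(G_F,\Gamma)$, and
$a_1,\ldots,a_m\in A^\tau(F)$. There are a finite extension $k'/k$, an element
$\tau'\in\Hom(G_{k'},\Gamma)$, and points $P_j\in A^{\tau'}(k')$ with the
following properties.

1) At every place of $k'$ above $v$ the completion is $F$, $\tau'$ induces
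$\tau$, and $P_j-a_j\in pA^\tau(F)$.

2) The other places of $S$ split completely in $k'$. Above them $\tau'$ is
trivial and the $P_j$ are divisible by $p$.

3) The family $A_i^{\tau'}$ is $p$-general, with nodal places $v_i$ not above
$v$.
\end{lemma}

\begin{proof}
By Krasner's lemma and weak approximation there is a field $k_1$ with
$k_1\otimes_kk_v=F$ in which the other places of $S$ split completely, and there
is a $\tau'$ over $k_1$ with the required localizations. Moret-Bailly
\cite{MB} showed that, given non-empty open sets of local points of a smooth
geometrically connected variety at finitely many places, there is a point over a
finite extension, totally split at these places, all of whose conjugates lie in
the given sets. We apply this to $(A^{\tau'})^m$ over $k_1$. For 3), condition
(G1) provides a nodal place of $A_i$ which is different from $v$ and prime to
$p$, and this place splits completely in $k'$.
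\end{proof}

In the following we fix a place $w$ of $k'$ above $v$. We apply the results of
the last two sections with a sufficiently large finite set of places containing
those above $S$. An admissible class is \emph{concentrated at $w$} if it is
trivial at all other places of this set. By Lemma \ref{lift} we can prescribe
its value at $w$ within the local condition.

\subsection*{Generators of type (I)}
Let $\mathcal F$ be a finite set of triples $(v,F,\tau)$ as in Lemma \ref{glob}.
We assume that it contains, for each $v\in S$, the triples in which $\tau$ is
trivial and $F$ is $k_v$ or its unramified quadratic extension. Let $\Fil^m$ be
the subgroup of $\bigoplus_{v\in S}\CH_0(X_v)/n$ generated by the classes
$N_F\rho^\tau(u_{a_1}\cdots u_{a_m})$, for $(v,F,\tau)\in\mathcal F$ and
$a_j\in A^\tau(F)$. By Lemma \ref{nilp}, $\Fil^m=0$ for large $m$. We write
$\langle a_1,\ldots,a_m\rangle$ for the image of such a class in
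$$\gr^m=\Fil^m/(\Fil^{m+1}+p\Fil^m).$$
This symbol is symmetric and additive in each variable. So it depends only on
the $a_j$ modulo $p$.

\begin{proposition}\label{typeI}
For $m\geq2$, the map $\G\cap\Fil^m\to\gr^m$ is surjective. Consequently $\G$
contains $\mathcal P_v$ for all $v\in S$.
\end{proposition}

\begin{proof}
The first statement gives $\Fil^m\subseteq\G+\Fil^{m+1}$, because all groups are
killed by a power of $p$. Hence $\Fil^2\subseteq\G$, and the second statement
follows since $\mathcal F$ can be taken arbitrarily large.

Given $\langle a_1,\ldots,a_m\rangle$, choose $k'$, $\tau'$ and $P_j$ by Lemma
\ref{glob}, and put $W=u_{P_3}\cdots u_{P_m}$. Let $K/k'$ be the quadratic
extension of Corollary \ref{odd} for the family $A_i^{\tau'}$. All completions
of $(K,\tau')$ above $S$ belong to $\mathcal F$. We take $\chi_w=0$.

\smallskip
\emph{The case of odd $p$.} By polarization we can assume $a_1=a_2=a$. Let
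$\sigma$ be admissible and concentrated at $w$ with value $\delta(a)$. Theorem
\ref{twist} gives $L/K$, split above $S$, and $P\in A^{\tau'}(L)$. Consider
$$z=N_{L/k}\,\rho^{\tau'}(u_P\,u_{\pi^{p-3}P}\,W)\in T(X).$$
Let $w'$ be a place of $K$ above $S$. By Lemma \ref{kummer} we have $P=\pi x$
with $x=(x_j)\in A^{\tau'}(K_{w'})^p$, where $\sum x_j=-a$ if $w'$ lies above
$w$, and $\sum x_j=0$ otherwise. In $\F_p[\gamma]$ we have
$(\gamma^{-1}-1)\pi^{p-2}=-N$. So summation by parts shows that $w'$ contributes
$$\sum_j\langle(\pi x)_j,(\pi^{p-2}x)_j,P_3,\ldots,P_m\rangle
=-\Big\langle\sum_jx_j,\sum_jx_j,P_3,\ldots,P_m\Big\rangle$$
to the class of $z$ in $\gr^m$. There are two places above $w$, so this class is
$-2\langle a,a,a_3,\ldots,a_m\rangle$.

\smallskip
\emph{The case $p=2$.} We replace $k'$ by $K$, and $w$ by a place above it, so
that all ranks are odd. Let $\sigma$ be admissible and concentrated at $w$ with
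value $\delta(a_1)$. Then $\sigma+\delta(P_2)$ is admissible too. Theorem
\ref{twist} gives two distinct quadratic extensions $L_1,L_2$ of $k'$, split
above $S$, and points $Q_j\in A^{\tau'}(L_j)$ of trace zero whose Kummer classes
are $\sigma$ and $\sigma+\delta(P_2)$. Over $L=L_1L_2$ we can therefore write
$$P_2+Q_1+Q_2=2R.$$
By (G2) we have $A^{\tau'}(L)[2]=0$. Hence the conjugates of $R$ are $R$,
$R-Q_1$, $R-Q_2$ and $R-Q_1-Q_2$. The cycles
$$y_1=N_{L_1/k'}[Q_1]-2,\qquad y_2=N_{L/k'}[R]-2-2[P_2]$$
on $A^{\tau'}$ have degree zero and sum zero.

Let $w'$ be a place of $k'$ above $S$. Embed $L$ into $k'_{w'}$, and let $I$ be
the augmentation ideal of $\Z[A^{\tau'}(k'_{w'})]$. Recall that $I^2$ consists of
the elements of degree zero and sum zero. In this ring
$y_1=-u_{Q_1}u_{-Q_1}$, and
\begin{align*}
y_2&=[R](2+u_{-Q_1})(2+u_{-Q_2})-2-2[P_2]\\
&=[R]\,u_{-Q_1}u_{-Q_2}+2\big([R](2+u_{-Q_1}+u_{-Q_2})-1-[P_2]\big).
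\end{align*}
The last bracket has degree zero and sum $2R-Q_1-Q_2-P_2=0$, so it lies in
$I^2$. Put $z=N_{k'/k}\,\rho^{\tau'}((y_1+y_2)W)\in T(X)$. The contribution of
$w'$ to its class in $\gr^m$ is
$$\langle Q_1,Q_1+Q_2,P_3,\ldots,P_m\rangle
=\langle Q_1,P_2,P_3,\ldots,P_m\rangle.$$
Modulo $2$, the point $Q_1$ is $a_1$ at $w$ and zero at the other places above
$S$. So the class of $z$ is $\langle a_1,\ldots,a_m\rangle$.
\end{proof}

From now on we can calculate modulo the groups $\mathcal P_v$.

\subsection*{Generators of type (II)}
By \eqref{two} we can assume that $p=2$. Let $a\in A_i^\tau(F)$, and choose
$\gamma_0\in\Gamma$ acting as $-1$ on $A_i$. Take $k'$ and $\tau'$ as in Lemma
\ref{glob}, and let $\chi_w=0$. Let $\sigma\in H^1(k',A_i[2])$ be admissible for
$A_i^{\tau'}$ and concentrated at $w$ with value $\delta(a)$. Theorem \ref{twist}
gives a quadratic character $\chi$, trivial at $w$, and a point $P$ with Kummer
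class $\sigma$ on the twist of $A_i^{\tau'}$ by $\chi$. This twist is
$A_i^{\tau''}$ for $\tau''=\tau'\gamma_0^\chi$. Consider
$$z=N_{k'/k}\,\rho^{\tau''}(u_P)\in T(X).$$
Modulo $2$, the point $P$ is $a$ at $w$ and zero at the other places above $S$.
By \eqref{two}, the image of $z$ is congruent to $N_F\rho^\tau(u_a)$.

\subsection*{Generators of type (III)}
Let $F'/F$ be cyclic of degree $p$ and $a\in A^+(F')$. Apply Lemma \ref{glob},
with $\tau$ and $\tau'$ trivial, to the point $-N_{F'/F}a$. Projecting to $A^+$
we get $k'$ and a point $P_0\in A^+(k')$. Let $\chi_w$ be a character defining
$F'$. For $p=2$ put $K=k'$, and for odd $p$ let $K/k'$ be given by Corollary
\ref{odd}. If $L/K$ is as in Theorem \ref{twist} and $x\in A^+(L)$, put
$$z(x)=N_{L/k}\,\rho(u_x)-N_{K/k}\,\rho(u_{Nx})\in T(X).$$
A place $w'$ of $K$ above $S$ contributes $c_{L_{w'}/K_{w'}}(x)$ to the image of
$z(x)$ if it is not split in $L$, and an element of type (I) otherwise. The
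places which are not split are the $[K:k']$ places above $w$ and, for $p=2$,
possibly the $v_i$. Note that $[K:k']$ is prime to $p$.

Suppose first that $N_{F'/F}a=0$. Let $\sigma$ be admissible and concentrated at
$w$ with value $\delta_{F'}(a)$, with zero component in $A^-$. For odd $p$ we
take $\sigma$ in $H^1(k',A^\eta[p])$, and use the $p$-general family $A_i^\eta$.
Theorem \ref{twist} gives $P\in A^+(L)$. At each place above $w$ we have
$P\equiv a$ modulo $\pi A^+(F')$. Indeed, for odd $p$ the passage from one of the
two places to the other changes the sign of $\sigma$; it also inverts $\gamma$,
and so changes the sign of $\delta_{F'}$. At the $v_i$ the class $\sigma$ is
trivial, so $P$ lies in the image of $\pi$. By \eqref{crel}, the image of $z(P)$
is congruent to $[K:k']\,c_{F'/F}(a)$. Thus $c_{F'/F}(a)\in\G$.

In general we have $P_0=-N_{F'/F}(a+b)$ at $w$ for some $b\in A^+(F)$. So
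$\delta(P_0)$ is admissible by Lemma \ref{kummer}. Theorem \ref{twist} and Lemma
\ref{kummer} give an extension $L/K$ and $x\in A^+(L)$ with $Nx=-P_0$. At each
place above $w$, the point $x-a-b$ has norm zero. By the first case and
\eqref{crel}, such a place contributes $c_{F'/F}(a)$ modulo $\G$. If $p=2$ and
$v_i$ is not split, write $P_0=2b'$ at $v_i$. Then $x+b'$ has norm zero, and lies
in the image of $\pi$ by Lemma \ref{local}(1). So the contribution of $v_i$ is of
type (I). We conclude that $[K:k']\,c_{F'/F}(a)\in\G$. This completes the proof of
Theorem \ref{approx}.\qed

\section{Completions, examples}
\begin{proof}[Proof of Theorem \ref{main}]
The complex \eqref{E} is the product of its $p$-parts, so we fix $p$. Let $S$
consist of the infinite places, the places above $p$, and the places of bad
reduction of $X$ or $A$. Let
$(z_v)\in\prod_v\overline{\CH}_0(X_v)^{\wedge p}$ be orthogonal to $\Br(X)$.

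Orthogonality to $\Br(k)$ means that the degrees of the $z_v$ come from one
element of $\Z_p$. On the classes coming from $H^1(k,(A^+)^\vee)$, the
Brauer-Manin pairing is the Tate pairing with $\alb z_v$. As $\Sh(A^+)$ is
finite, the Cassels-Tate sequence \cite[I, Thm.\ 6.26]{Mi} shows that
$(\alb z_v)$ comes from $A^+(k)^{\wedge p}$. Since $(\deg,\alb)$ is surjective
over $k$, we can subtract an element of $\CH_0(X)^{\wedge p}$ and assume that all
$z_v$ have trivial degree and Albanese image. At the infinite places this is meant
modulo norms.

By Lemma \ref{good} we now have $z_v=0$ for $v\notin S$. For finite $v\in S$, the
quotient $\CH_0(X_v)/T(X_v)\cong\Z\oplus A^+(k_v)$ has finite torsion. Hence $z_v$
comes from $T_v=T(X_v)^{\wedge p}$, and
$$T(X_v)\cap p^e\CH_0(X_v)\subseteq pT(X_v)$$
for large $e$. For infinite $v$, the group $\overline{\CH}_0(X_v)$ is killed by
$2$, and $z_v$ lies in the image $T_v$ of $T(X_v)$. By Theorem \ref{approx} for
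$n=p^e$, the map
$$T(X)^{\wedge p}\to\bigoplus_{v\in S}T_v$$
is surjective modulo $p$. It is surjective because both sides are $p$-adically
complete. By Lemma \ref{good}, a preimage of $(z_v)_{v\in S}$ vanishes at all
places outside $S$, so it maps to $(z_v)$.
\end{proof}

Corollary \ref{cor} follows by taking $Y=A$ with $\Gamma$ trivial or diagonal in
1) and 2). In 3) we take for $Y_i$ the curve $y^2=f_i(x)$ with its point at
infinity, and for $\Gamma$ the group of even sign changes.

\begin{example}\label{exhyp}\rm
Let $f_i\in\Z[x]$ be monic of degree $2g_i+1$, and let $A_i$ be the Jacobian of
$y^2=f_i(x)$. An odd prime is nodal for $A_i$ if it divides the discriminant of
$f_i$ exactly once and does not divide the other discriminants
\cite[\S2]{HS}. For a large prime $\ell$ this is a condition modulo $\ell^2$ of
density about $1/\ell$. As $\sum1/\ell$ diverges, (G1) holds for a set of tuples
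$(f_1,\ldots,f_r)$ of density one. Condition (G2) says that $f_i$ has Galois
group $S_{2g_i+1}$, which holds with density one by Hilbert's irreducibility
theorem. That almost all members of these families satisfy (G3) is proved in
\cite{Du} for elliptic curves and in \cite{LSTX} for higher genus.
\end{example}

\begin{example}\rm
The local groups in Theorem \ref{approx} do not vanish in general. If all roots
of $f$ are real, then the Jacobian $A$ of $y^2=f(x)$ has $2^g$ real components,
and $\overline{\CH}_0(A_\R)$ is the $\F_2$-vector space with these components as
a basis \cite{CI}. The image of $T(A_\R)$ has dimension $2^g-g-1$. So for a
general such surface $A$ over $\Q$, finiteness of $\Sh$ gives a zero-cycle of
degree zero and sum zero with an odd number of points on each of the four real
components.
\end{example}

\end{document}
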